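\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{quest}[theorem]{Question}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
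\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ext}[3]{\left(\begin{smallmatrix}#1&#2\\0&#3\end{smallmatrix}\right)}
\DeclareMathOperator{\dom}{Dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Operator pencils and the noncommutative Levi problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Scherer, Shalit and Shamovich related the NC functions on the unit ball of an operator space to a spectral radius and to the invertibility of operator pencils. We treat arbitrary NC domains $\Omega$ that admit a uniform exhaustion. We prove that the envelope of holomorphy of $\Omega$ is obtained by linear algebra alone: it is the closure $\wh\Omega$ of $\Omega$ under similarities, extensions, and kernels and cokernels of intertwiners. Every NC function that is bounded on the members of the exhaustion is a matrix coefficient of the inverse of a linear pencil of Hilbert space operators, and the pencil can be chosen to be invertible exactly on $\wh\Omega$. Thus no convexity hypothesis is needed in the noncommutative Levi problem: a domain closed under these operations is automatically pseudoconvex, and is a domain of existence, at every level. We deduce intrinsic characterizations of the invertibility domains and the spectral radius functions of operator pencils. Finally, we describe the pseudoconvex neighborhoods of a compact subset of $\bC^d$ in terms of almost diagonal matrices.
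\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}

The Levi problem asks for a geometric description of the natural domains of holomorphic functions. In $\bC^d$ the answer is pseudoconvexity \cite{Hor}. Spectral theory is a rich source of such domains. The logarithm of the spectral radius of an analytic family of operators is plurisubharmonic \cite{Ves}, and S{\l}odkowski \cite{Slo} identified the spectra of analytic operator functions of one variable with analytic multifunctions.

For noncommutative (NC) functions, the corresponding objects are the linear pencils
\[
L_A(X)=I-\sum_{j=1}^d X_j\otimes A_j,\qquad A\in B(\cH)^d,
\]
where $X$ ranges over $d$-tuples of matrices of all sizes. Write $\dom(L_A^{-1})$ for the set of $X$ at which $L_A(X)$ is invertible. A \emph{realization} of an NC function $f$ is a triple $(A,b,c)$, with $b,c\in\cH$, such that
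\begin{equation}\label{eq:real}
f(X)=(I\otimes b)^*L_A(X)^{-1}(I\otimes c).
\end{equation}
An NC rational function that is regular at $0$ has a finite dimensional realization, and the minimal one determines its domain \cite{KVV09,Vol}. Augat, Martin and Shamovich \cite{AMS} constructed operator realizations of uniformly analytic functions near the origin, and global ones for entire functions. Bounded functions on a free polyhedron $\{X:\|p(X)\|<1\}$ have transfer function realizations \cite{AM1,BMV}.

For the NC unit ball $\bB_\cE$ of an operator space $\cE$, Shalit and Shamovich \cite{SS} showed that the similarity envelope is $\{\rho_\cE<1\}$, where $\rho_\cE$ is a spectral radius. Scherer, Shalit and Shamovich \cite{SSS} studied how $\rho_\cE$ depends on $\cE$; their Question 1.1 has since been answered by Tornes \cite{Tor}. They determined when a pencil is invertible on a ball that includes an operator level, and proposed viewing $\log\rho_\cE$ as a plurisubharmonic exhaustion function which governs the algebra $\cO(\bB_\cE)$ \cite[Theorem 6.1 and Remark 8.3]{SSS}. They also stressed that the domain of an operator realization, even a minimal one, can be smaller than the domain of the function \cite[Example 6.7]{SSS}.

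This leaves three basic questions. What are the natural domains of NC functions? Which sets are domains of pencils? Does an NC function always have a realization that is valid on its whole domain? To our knowledge, answers were available only in special cases such as those above. We answer all three for \emph{uniform domains}. These are increasing unions of bounded sets $U_k$, closed under direct sums, such that $U_{k+1}$ contains a neighborhood of $U_k$ whose radius does not depend on the matrix size (Definition \ref{def:uniform}). No convexity or connectedness is assumed. The algebra $\cO(\Omega)$ consists of the NC functions that are bounded on every $U_k$.

Regard tuples of matrices as modules over the free algebra. Let $\wh\Omega$ be the smallest set containing $\Omega$ which is closed under similarities, extensions, and kernels and cokernels of module maps. Our main result is the following.

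\begin{thmA}[Theorem \ref{thm:main}]\label{A}
Let $\Omega$ be a uniform domain containing $0$. Every $f\in\cO(\Omega)$ has a realization $(A,b,c)$ on a separable Hilbert space such that $L_A^{-1}$ is bounded on every $U_k$ and
\[
\dom(L_A^{-1})=\wh\Omega .
\]
\end{thmA}

The assumption $0\in\Omega$ can be dropped if the constant term of the pencil is allowed to be arbitrary (Theorem \ref{thm:affine}). Although $\wh\Omega$ is defined algebraically, Theorem \ref{A} shows that it is the envelope of holomorphy.

\begin{thmA}[Theorem \ref{thm:envelope}]\label{B}
Let $\Omega$ be a uniform domain containing $0$. Every $f\in\cO(\Omega)$ extends uniquely to an NC function on $\wh\Omega$. Every level of $\wh\Omega$ is pseudoconvex, and a generic $f$ cannot be continued across any boundary point at any level. The continuous unital homomorphisms $\cO(\Omega)\to M_m$ are exactly the evaluations at points of $\wh\Omega$.
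\end{thmA}

In particular, the solution of the noncommutative Levi problem involves no convexity condition.

\begin{thmA}[Theorem \ref{thm:levi}]\label{C}
For a set $\Omega$ of matrix tuples containing $0$, the following are equivalent:
\begin{enumerate}
\item $\Omega=\dom(L_A^{-1})$ for some tuple $A$ of Hilbert space operators.
\item $\Omega$ is a uniform domain closed under similarities, kernels and cokernels.
\item $\Omega$ is a uniform domain, and every continuous unital homomorphism from $\cO(\Omega)$ to a matrix algebra is evaluation at a point of $\Omega$.
\end{enumerate}
\end{thmA}

Uniformity is essential here (Example \ref{ex:nonuniform}). For balanced domains the envelope is always described by a spectral radius, as it is for operator space balls.

\begin{thmA}[Theorem \ref{thm:balanced}]\label{D}
If $\Omega$ is a balanced uniform domain, then there is an operator tuple $A$ such that $\rho(\sum_jX_j\otimes A_j)<1$ if and only if every composition factor of $X$ occurs in a point of $\Omega$. The set of these $X$ is $\wh\Omega$.
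\end{thmA}

This leads to a characterization of the spectral radius functions of pencils (Corollary \ref{cor:radius}). Lastly, the algebraic envelope recovers classical pseudoconvexity. For a compact set $K\subset\bC^d$, let $\Omega(K,\delta)$ consist of the tuples at distance less than $\delta$ from a diagonal tuple with joint spectrum in $K$.

\begin{thmA}[Theorem \ref{thm:scalar}]\label{E}
The scalar levels of the sets $\wh{\Omega(K,\delta)}$, $\delta>0$, are pseudoconvex neighborhoods of $K$, and every pseudoconvex neighborhood of $K$ contains one of them.
\end{thmA}

The proof of Theorem \ref{A} takes place in the algebra $\cC$ obtained from a free algebra by inverting the pencils of the points of $\Omega$. NC functions are linear functionals on $\cC$, and a pencil is invertible over $\cC$ exactly when its point belongs to $\wh\Omega$. This part adapts known ideas: Cohn's universal localization \cite{Cohn}, Schofield's description of localizations of hereditary rings by subcategories \cite{Sch}, Taylor's resolution of the free algebra \cite{Tay}, and Tannaka duality \cite{DM}. We give direct proofs of what we need. We then put an operator algebra norm on $\cC$, in the spirit of the factorization norms of Blecher and Paulsen \cite{BP}. The main new point is that this norm makes a given function continuous, while passing to the completion creates no new inverses.

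\subsection{Definitions and notation}

Let $M_{m,n}$ denote the complex $m\times n$ matrices, $M_n=M_{n,n}$, and $\bM^d=\bigsqcup_{n\ge1}M_n^d$. Operations on tuples are coordinatewise, and $\|X\|=\max_j\|X_j\|$. The $n$th level of $\Omega\subset\bM^d$ is $\Omega_n=\Omega\cap M_n^d$. We write $0$ for the origin of $M_1^d$ and $0_m$ for that of $M_m^d$. For a matrix $B$, let $B^{[j]}$ be the tuple with $B$ in position $j$ and zeros elsewhere.

An \emph{intertwiner} $T\colon X\to Y$ is a matrix with $TX=YT$. Its \emph{kernel} is the restriction of $X$ to $\ker T$, and its \emph{cokernel} is the tuple induced by $Y$ on the quotient by $\ran T$. These are defined up to similarity and are ignored when the space is zero. An \emph{extension} of $X$ and $Y$ is a tuple $\ext YZX$ with $Z$ arbitrary. Borrowing a term from representation theory, we call a subset of $\bM^d$ \emph{wide} if it is closed under similarities, extensions, kernels and cokernels. Thus $\wh\Omega$ is the smallest wide set containing $\Omega$. The set of tuples similar to a point of $\Omega$ is denoted by $\wt\Omega$.

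An \emph{NC set} is a subset $\Omega\subset\bM^d$ closed under direct sums. An \emph{NC function} on $\Omega$ assigns to $X\in\Omega_n$ a matrix $f(X)\in M_n$ so that $Tf(X)=f(Y)T$ for every intertwiner $T\colon X\to Y$ between points of $\Omega$. This is equivalent to respecting direct sums and similarities \cite[Proposition 2.1]{KVV}. We write $\cF(\Omega)$ for the algebra of all NC functions, with no regularity assumed, and $z_1,\dots,z_d$ for the coordinates. NC functions extend uniquely to $\wt\Omega$, and we do not distinguish them from these extensions.

The next definition is modeled on the exhausting sequences of Agler and McCarthy \cite{AM2}.

\begin{definition}\label{def:uniform}
A \emph{uniform domain} is a set $\Omega=\bigcup_{k\geq 1}U_k$, together with the sequence $U_1\subset U_2\subset\cdots$, where the $U_k$ are bounded NC sets and there are $\delta_k\in(0,1]$ such that
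\[
X\in U_k,\quad\|Z\|\le\delta_k\quad\Longrightarrow\quad X+Z\in U_{k+1}.
\]
Except in Section \ref{sec:affine}, we assume that $0\in U_1$. We let $\cO(\Omega)$ be the Fr\'echet algebra of NC functions for which $\|f\|_k=\sup_{X\in U_k}\|f(X)\|$ is finite for every $k$.
\end{definition}

Operator space balls are uniform domains, with $U_k=(1-2^{-k})\bB_\cE$, and then $\cO(\bB_\cE)$ is the algebra studied in \cite{SSS}. Free polyhedra and interiors of free spectrahedra are further examples. For every uniform domain, $\wt\Omega$ is closed under extensions, because $\ext YZX$ is similar to $\ext Y{tZ}X$ for all $t\ne0$.

\section{Pencils and wide sets}

\subsection{Pencils over an algebra}

Let $\cA$ be a unital algebra and $a\in\cA^d$. Put $X\cdot a=\sum_jX_j\otimes a_j$ and $L_a(X)=I-X\cdot a$. Let $\dom(L_a^{-1})$ be the set of $X$ for which $L_a(X)$ has an inverse $R_a(X)$ over $\cA$. Linear maps on $\cA$ are applied to matrices entrywise.

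\begin{lemma}\label{lem:wide}
The set $\dom(L_a^{-1})$ is wide. If $T\colon X\to Y$ is an intertwiner between two of its points, then $TR_a(X)=R_a(Y)T$. Moreover,
\begin{equation}\label{eq:triang}
R_a\begin{pmatrix}Y&Z\\0&X\end{pmatrix}=\begin{pmatrix}R_a(Y)&R_a(Y)(Z\cdot a)R_a(X)\\0&R_a(X)\end{pmatrix}.
\end{equation}
\end{lemma}

\begin{proof}
The two formulas, and closure under similarities and extensions, are immediate. Choose bases in which $T=\ext0I0$. Any matrices $P,Q$ over $\cA$ with $TP=QT$ are then block upper triangular. This applies both to $L_a(X),L_a(Y)$ and to their inverses. Hence the diagonal blocks of $L_a(X)$ and $L_a(Y)$ are invertible, and these include the pencils of the kernel and the cokernel.
\end{proof}

\subsection{The backward shifts}

Let $\cW$ contain $0$ and be closed under similarities and extensions. For $f\in\cF(\cW)$ and $X,Y\in\cW$ one has
\[
f\begin{pmatrix}Y&Z\\0&X\end{pmatrix}=\begin{pmatrix}f(Y)&\Delta f(Y,X)(Z)\\0&f(X)\end{pmatrix},
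\]
where $\Delta f(Y,X)$ is linear. For intertwiners $P\colon Y\to Y'$ and $Q\colon X'\to X$, and for an arbitrary matrix $T$ of the right size,
\begin{align}
\Delta f(Y',X')(PZQ)&=P\,\Delta f(Y,X)(Z)\,Q,\label{eq:natural}\\
\Delta f(Y,X)(YT-TX)&=f(Y)T-Tf(X).\label{eq:diff}
\end{align}
These facts follow from the intertwining property; see \cite[Chapter 2]{KVV}. Define linear operators $S_1,\dots,S_d$ on $\cF(\cW)$ by
\[
(S_jf)(Y)=\Delta f(Y,0_m)(I^{[j]}),\qquad Y\in\cW_m .
\]

\begin{proposition}\label{prop:shift}
For every $X\in\cW$, the matrix $L_S(X)$ is invertible over $\operatorname{End}\cF(\cW)$, and $(R_S(X)_{pq}f)(0)=f(X)_{pq}$ for all $f\in\cF(\cW)$.
\end{proposition}

\begin{proof}
Write $\cF=\cF(\cW)$ and fix $X\in\cW_n$. For a column $h\in\cF^n$ set
\[
h[Y,T]=\sum_qh_q(Y)Te_q\in\bC^m,\qquad Y\in\cW_m,\ T\in M_{m,n}.
\]
This expression is linear in $T$, and $Ph[Y,T]=h[Y',PT]$ for intertwiners $P\colon Y\to Y'$. Every family with these two properties comes from a unique $h$. Define
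\[
\Theta_X\colon\bC^n\oplus(\cF^n)^d\to\cF^n,\qquad\Theta_X(\gamma,g_1,\dots,g_d)=\gamma+\sum_j(g_jz_j-X_jg_j),
\]
where $g_jz_j$ is the entrywise product and $X_j$ acts on the column $g_j$. Then
\begin{equation}\label{eq:theta}
\Theta_X(\gamma,g)[Y,T]=T\gamma+\sum_jg_j[Y,Y_jT-TX_j].
\end{equation}

We claim that $\Theta_X$ is bijective. Given $h$, put
\[
\gamma=h[X,I],\qquad g_j[Y,B]=\sum_q\Delta h_q(Y,X)(B^{[j]})e_q .
\]
By \eqref{eq:natural} this defines $g_j\in\cF^n$, and \eqref{eq:diff} gives $\Theta_X(\gamma,g)=h$. Conversely, suppose $\Theta_X(\gamma,g)=0$. Evaluating \eqref{eq:theta} at $[X,I]$ gives $\gamma=0$. Evaluating it at $\left[\ext YZX,\binom0I\right]$, and using the intertwiner $\binom I0\colon Y\to\ext YZX$, gives $\sum_jg_j[Y,Z_j]=0$ for all $Y$ and $Z$. Hence $g=0$.

For the point $0$, the construction shows that $\Theta_0^{-1}f=(f(0),S_1f,\dots,S_df)$. Consequently
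\[
L_S(X)g=\Theta_X(g(0),S_1g,\dots,S_dg),\qquad g\in\cF^n,
\]
so $L_S(X)$ is a composition of two bijections. By \eqref{eq:theta}, $(L_S(X)g)[X,I]=g(0)$. Taking $g=R_S(X)(fe_q)$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:tannaka}
Let $\cW$ be wide and $X\in\cW_n$. If a nonzero subspace $\cM\subset\bC^n$ is invariant under $f(X)$ for every $f\in\cF(\cW)$, then $X|_\cM\in\cW$.
\end{lemma}

\begin{proof}
Call an invariant subspace of a point of $\cW$ \emph{admissible} if it is zero or the restriction to it lies in $\cW$. The range of an intertwiner between points of $\cW$ is the kernel of the map onto its cokernel, so it is admissible. It follows that admissible subspaces are closed under images and preimages by such intertwiners, and under sums and intersections.

The action of $X$ on $M_n$ by left multiplication is a direct sum of copies of $X$. Let $P(X)\subset M_n$ be the smallest admissible subspace containing $I$. If $T$ commutes with $X$, then $B\mapsto TB-BT$ is an intertwiner of $M_n$ that annihilates $I$. Hence $P(X)$ is contained in the bicommutant of $X$.

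For a finite set $F\subset\cW$, let $P(F)=P(\bigoplus_{Y\in F}Y)$. Its elements are block diagonal matrices $\bigoplus B_Y$ with $TB_Y=B_{Y'}T$ for all intertwiners $T\colon Y\to Y'$. If $F\subset F'$, then compression is an intertwiner taking $I$ to $I$. Considering the image of $P(F')$ and the preimage of $P(F)$, we see that it maps $P(F')$ onto $P(F)$. We obtain an inverse system of finite dimensional spaces with surjective maps. Its limit maps onto every term, since the dual direct system has injective maps. An element of the limit is an NC function on $\cW$. Thus every element of $P(X)$ has the form $f(X)$.

For $v\in\bC^n$, the subspace $P(X)v$ is admissible and contains $v$. Therefore $\cM=\sum_{v\in\cM}P(X)v$ is admissible.
\end{proof}

\subsection{The algebra of resolvents}

Fix a uniform domain $\Omega$. Let $\cC$ be the universal unital algebra generated by $a_1,\dots,a_d$ and by the entries of matrices $R(X)$, $X\in\Omega$, subject to
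\[
L_a(X)R(X)=R(X)L_a(X)=I .
\]
We abbreviate $L=L_a$ and $R=R_a$, and put $\cD=\dom(L_a^{-1})$. By Lemma \ref{lem:wide}, $\cD\supset\wh\Omega$.

If $\cW\supset\Omega$ is closed under similarities and extensions, then by Proposition \ref{prop:shift} the algebra $\cC$ acts on $\cF(\cW)$, with $a_j$ acting as $S_j$. Each $f\in\cF(\cW)$ therefore defines a linear functional $\Lambda_f(x)=(xf)(0)$ on $\cC$, and
\begin{equation}\label{eq:Lambda}
\Lambda_f(R(X))=f(X),\qquad\Lambda_f(R(X)a_j)=(S_jf)(X),\qquad X\in\cW\cap\cD .
\end{equation}
For $f\in\cF(\Omega)$ we use $\cW=\wt\Omega$.

\begin{lemma}\label{lem:form}
Every matrix over $\cC$ has the form $WR(X)V$, with $X\in\Omega$ and scalar matrices $V,W$.
\end{lemma}

\begin{proof}
Similarities can be absorbed in $V$ and $W$, so we may allow $X\in\wt\Omega$. Using direct sums, it suffices to treat elements of $\cC$, and those of the required form make up a subspace. It contains $1=R(0)$, the entries of each $R(X)$, and $a_j$, which is a corner of $R\ext0{1^{[j]}}0$. It is closed under products because, for a scalar matrix $B$,
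\[
R(X)BR(X')=R(X)B+R(X)\big((BX')\cdot a\big)R(X'),
\]
and the last term is a corner of $R\ext X{BX'}{X'}$ by \eqref{eq:triang}.
\end{proof}

\begin{theorem}\label{thm:algebraic}
We have $\cD=\wh\Omega$. Every $f\in\cF(\Omega)$ has a unique extension $\wh f\in\cF(\wh\Omega)$. If $R(Y)=WR(X)V$ with $X\in\Omega$, then
\begin{equation}\label{eq:hat}
\wh f(Y)=\Lambda_f(R(Y))=Wf(X)V .
\end{equation}
\end{theorem}

\begin{proof}
By Lemma \ref{lem:wide} and \eqref{eq:Lambda}, the formula $\wh f(Y)=\Lambda_f(R(Y))$ defines an NC extension of $f$ to $\cD$. Fix $Y\in\cD_m$ and write $R(Y)=WR(X)V$ as in Lemma \ref{lem:form}. Applying \eqref{eq:Lambda} with $\cW=\cD$, we see that every $h\in\cF(\cD)$ satisfies $h(Y)=Wh(X)V$. So extensions to $\cD$ are unique. In particular, $f\mapsto\wh f(Y)=Wf(X)V$ is a unital homomorphism that sends $z_j$ to $Y_j$.

Let $\cM$ be the span of the ranges of the matrices $f(X)V$, $f\in\cF(\Omega)$. By multiplicativity,
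\[
Wg(X)v=\wh g(Y)Wv,\qquad v\in\cM,\ g\in\cF(\Omega).
\]
Thus $\cM$ and $\cN=\cM\cap\ker W$ are invariant under every $g(X)$. By Lemma \ref{lem:tannaka}, the restrictions of $X$ to them lie in $\wh\Omega$, if nonzero. Since $WV=I$, the map $W$ induces a similarity between $Y$ and the tuple induced by $X$ on $\cM/\cN$. Hence $Y\in\wh\Omega$.
\end{proof}

\section{An operator algebra norm}

We continue with a fixed uniform domain $\Omega$.

\begin{lemma}\label{lem:cauchy}
Let $f\in\cO(\Omega)$. Then $\|S_jf\|_k\le\delta_k^{-1}\|f\|_{k+1}$. If $X\in U_k$ and $\|Z\|\le\delta_k/2$, then
\[
\|f(X+Z)-f(X)\|\le2\delta_k^{-1}\|f\|_{k+1}\|Z\| .
\]
\end{lemma}

\begin{proof}
For the first bound, take the corner of $f$ at $\ext X{\delta_kI^{[j]}}{0_n}\in U_{k+1}$, where $X\in U_k$ has size $n$. For the second, assume $Z\ne0$ and let $t=\delta_k/(2\|Z\|)$. Then $\ext{X+Z}{tZ}X\in U_{k+1}$, and by \eqref{eq:diff} the corner of $f$ at this point is $t(f(X+Z)-f(X))$.
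\end{proof}

Fix numbers $0<\eps_k\le\delta_k^2/16$. A \emph{generator} is a matrix over $\cC$ of the form $\eps_kR(X)a_j$ with $X\in U_k$. For $f\in\cO(\Omega)$ put
\begin{equation}\label{eq:Ceps}
C_\eps(f)=5d\sum_{k\ge1}\frac{\sqrt{\eps_k}}{\delta_k\delta_{k+1}}\|f\|_{k+2}.
\end{equation}
The next lemma is the only substantial use of uniformity. Its point is that one may couple generators coming from all the sets $U_k$ at once.

\begin{lemma}\label{lem:feedback}
Let $G$ be a finite direct sum of generators and let $\alpha$ be a scalar contraction of the same size. Then $I-G\alpha$ is invertible over $\cC$, and for every $f\in\cO(\Omega)$,
\[
\big\|\Lambda_f\big((I-G\alpha)^{-1}G\big)\big\|\le C_\eps(f).
\]
\end{lemma}

\begin{proof}
We may permute the summands, and add summands $\eps_kR(0)a_1$ while extending $\alpha$ by zero. Thus we may assume that
\[
G=R(X)(P\cdot a)D,\qquad X=\bigoplus_{k=1}^KX^{(k)},\qquad D=\bigoplus_{k=1}^K\eps_kI,
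\]
where $X^{(k)}\in U_k$ and $P$ is a tuple of diagonal projections. Note that $D$ commutes with $X$ and $P$. Set $Y=X+D^{1/2}P\alpha D^{1/2}$. Then
\begin{equation}\label{eq:factor}
I-G\alpha=R(X)L(X+DP\alpha)=R(X)D^{1/2}L(Y)D^{-1/2}.
\end{equation}

Let $Y^{(k)}$ and $D_k$ be the compressions of $Y$ and $D$ to the first $k$ blocks. Omitting $Y^{(0)}$, we have
\[
Y^{(k)}=\big(Y^{(k-1)}\oplus X^{(k)}\big)+Z^{(k)},
\]
where $Z^{(k)}$ is supported in the last block row and the last block column. Each of these contains a factor $\sqrt{\eps_k}$, so $\|Z^{(k)}\|\le2\sqrt{\eps_k}\le\delta_k/2$. If $Y^{(k-1)}\in U_k$, it follows that $Y^{(k)}\in U_{k+1}$. By induction, $Y=Y^{(K)}\in\Omega$. Now \eqref{eq:factor} shows that $I-G\alpha$ is invertible, and that
\[
(I-G\alpha)^{-1}G=D^{1/2}R(Y)(P\cdot a)D^{1/2}.
\]
By \eqref{eq:Lambda}, the image of this matrix under $\Lambda_f$ is $\sum_jD^{1/2}(S_jf)(Y)D^{1/2}P_j$.

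For $g\in\cO(\Omega)$, let $t_k=\|D_k^{1/2}g(Y^{(k)})D_k^{1/2}\|$ and $t_0=0$. Lemma \ref{lem:cauchy}, applied at $Y^{(k-1)}\oplus X^{(k)}\in U_k$, gives
\[
t_k\le t_{k-1}+\eps_k\|g\|_k+4\sqrt{\eps_k}\,\delta_k^{-1}\|g\|_{k+1}\le t_{k-1}+5\sqrt{\eps_k}\,\delta_k^{-1}\|g\|_{k+1}.
\]
Take $g=S_jf$, use $\|S_jf\|_{k+1}\le\delta_{k+1}^{-1}\|f\|_{k+2}$, and sum over $k$ and $j$.
\end{proof}

Let $\cT$ be the set of rectangular matrices over $\cC$ of the form
\begin{equation}\label{eq:lft}
x=\beta_{00}+\beta_{01}(I-G\beta_{11})^{-1}G\beta_{10},
\end{equation}
where $G$ is a finite direct sum of generators and $\beta=(\beta_{il})_{i,l=0}^1$ is a scalar contraction. For a matrix $x$ over $\cC$ define
\[
\|x\|_\eps=\inf\{t>0:t^{-1}x\in\cT\}.
\]

\begin{proposition}\label{prop:norm}
The quantities $\|\cdot\|_\eps$ are finite seminorms with the following properties.
\begin{enumerate}
\item They agree with the operator norm on scalar matrices, and
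\[
\|x\oplus y\|_\eps=\max\{\|x\|_\eps,\|y\|_\eps\},\qquad\|xy\|_\eps\le\|x\|_\eps\|y\|_\eps .
\]
\item $\|R(X)\|_\eps\le1+d\|X\|/\eps_k$ for $X\in U_k$.
\item If $C_\eps(f)<\infty$, then $|\Lambda_f(x)|\le(|f(0)|+C_\eps(f))\|x\|_\eps$ for $x\in\cC$.
\item If $x\in M_m(\cC)$ and $\|x\|_\eps<1$, then $I-x$ is invertible in $M_m(\cC)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The set $\cT$ contains the scalar contractions and the generators, and is closed under direct sums. To see that it is closed under products, observe that for $x$ as in \eqref{eq:lft}, the value $y=xu$ is determined by the uniquely solvable system
\[
\binom ys=\beta\binom ur,\qquad r=Gs .
\]
If $x'$ is given by $G'$ and $\beta'$, then $y=xx'u$ is determined by
\[
\binom v{s'}=\beta'\binom u{r'},\qquad\binom ys=\beta\binom vr,\qquad\binom r{r'}=(G\oplus G')\binom s{s'} .
\]
The first two equations define a scalar matrix $(u,r,r')\mapsto(y,s,s')$, which is a composition of contractions. Hence $xx'\in\cT$.

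A convex combination of $x$ and $y$ is a compression of $x\oplus y$, so $\cT$ is convex and balanced at each size. The identity $R(X)=I+\sum_j(R(X)a_j)X_j$ gives (2). Together with $a_j=R(0)a_j$, it shows that the seminorms are finite. The character $a_j\mapsto0$ of $\cC$ maps \eqref{eq:lft} to $\beta_{00}$, which gives the assertion about scalar matrices. This proves (1), and (3) follows from Lemma \ref{lem:feedback}.

For (4), write $x=tx_0$ with $0<t<1$ and $x_0\in\cT$. Multiplying the first block row of $\beta$ by $t$, we obtain \eqref{eq:lft} with $\|\beta_{00}\|<1$. Both diagonal blocks of
\[
\begin{pmatrix}I-\beta_{00}&-\beta_{01}\\-G\beta_{10}&I-G\beta_{11}\end{pmatrix}
\]
are invertible over $\cC$. The two Schur complements are $I-x$ and $I-G\alpha$, where
\[
\alpha=\beta_{11}+\beta_{10}(I-\beta_{00})^{-1}\beta_{01}.
\]
For a scalar vector $r$ and $u=(I-\beta_{00})^{-1}\beta_{01}r$ we have $\beta\binom ur=\binom u{\alpha r}$, so $\alpha$ is a contraction. By Lemma \ref{lem:feedback}, $I-G\alpha$ is invertible. Therefore so is $I-x$.
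\end{proof}

Let $\cB_\eps$ be the completion of the quotient of $\cC$ by the ideal of elements of seminorm zero. The Blecher--Ruan--Sinclair theorem \cite{BRS} states that a unital algebra with matrix norms satisfying (1) has a unital completely isometric representation on a Hilbert space. Thus $\cB_\eps$ is a unital operator algebra. It is separable, because $X\mapsto R(X)$ is continuous on each level of $\Omega$.

\begin{corollary}\label{cor:inverse}
The image of $L(Y)$ is invertible over $\cB_\eps$ if and only if $Y\in\wh\Omega$.
\end{corollary}

\begin{proof}
If the image is invertible, there is a matrix $y$ over $\cC$ with $\|I-yL(Y)\|_\eps<1$ and $\|I-L(Y)y\|_\eps<1$. By Proposition \ref{prop:norm}(4), $L(Y)$ has a left inverse and a right inverse over $\cC$. Hence $Y\in\wh\Omega$ by Theorem \ref{thm:algebraic}. The converse follows from the same theorem.
\end{proof}

\section{Global realizations}

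\subsection{The main theorem}

By a \emph{representation} of an operator algebra we mean a unital completely contractive homomorphism into the operators on a separable Hilbert space.

\begin{lemma}\label{lem:reps}
Let $\cB$ be a separable unital operator algebra.
\begin{enumerate}
\item Every bounded functional on $\cB$ has the form $x\mapsto\langle\pi(x)c,b\rangle$ for a representation $\pi$.
\item If $x\in M_m(\cB)$ is not invertible, then $\pi(x)$ is not invertible for some representation $\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
A bounded functional on $\cB$ extends to a separable $C^*$-algebra containing $\cB$, where it is a matrix coefficient of a $*$-representation. This gives (1).

For (2), passing to the adjoint algebra if necessary, we may assume that $x$ is not left invertible. Then $\{rx:r\in M_{1,m}(\cB)\}$ is not dense in $M_{1,m}(\cB)$, so it is annihilated by a nonzero bounded functional $\varphi$. By (1) and a direct sum, we can write
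\[
\varphi(r)=\sum_q\langle\sigma(r_q)\xi_q,\eta\rangle
\]
for a representation $\sigma$. Let $Q$ be the projection onto the closure $\cK$ of $\sigma(\cB)^*\eta$. Since $\cK^\perp$ is invariant, the compression $\pi$ of $\sigma$ to $\cK$ is a representation, and $\pi(y)Q=Q\sigma(y)$. The vector $(Q\xi_q)_q$ is nonzero because $\varphi\ne0$. The equations $\varphi(rx)=0$ say that $Q\sum_q\sigma(x_{pq})\xi_q=0$ for every $p$. Hence this vector is in the kernel of $\pi(x)$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $\Omega$ be a uniform domain and $f\in\cO(\Omega)$. There are a separable Hilbert space $\cH$, a tuple $A\in B(\cH)^d$ and vectors $b,c\in\cH$ such that
\begin{enumerate}
\item $\dom(L_A^{-1})=\wh\Omega$;
\item $\sup_{X\in U_k}\|L_A(X)^{-1}\|<\infty$ for every $k$;
\item $\wh f(Y)=(I\otimes b)^*L_A(Y)^{-1}(I\otimes c)$ for all $Y\in\wh\Omega$.
\end{enumerate}
\end{theorem}

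\begin{proof}
Choose the $\eps_k$ so small that the series \eqref{eq:Ceps} converges. By Proposition \ref{prop:norm}(3), $\Lambda_f$ induces a bounded functional on $\cB_\eps$. Write it as $\langle\pi_0(\cdot)c,b\rangle$ for a representation $\pi_0$.

Choose a countable set $\{Y^{(i)}\}_{i\geq 1}\subset\bM^d\setminus\wh\Omega$, possibly empty, which is dense in each level of this complement. By Corollary \ref{cor:inverse} and Lemma \ref{lem:reps}, there are representations $\pi_i$ for which $\pi_i(L(Y^{(i)}))$ is not invertible. Let $\pi=\bigoplus_{i\ge0}\pi_i$ and $A_j=\pi(a_j)$.

For $Y\in\wh\Omega$, the operator $\pi(R(Y))$ is the inverse of $L_A(Y)$. Thus (2) follows from Proposition \ref{prop:norm}(2), and (3) from \eqref{eq:hat}. The set where $L_A$ is not invertible is closed at each level and contains every $Y^{(i)}$. It therefore contains $\bM^d\setminus\wh\Omega$, which proves (1).
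\end{proof}

Property (2) is stronger than invertibility on $\Omega$; see \cite[Example 6.4 and Remark 6.6]{SSS}.

\subsection{Domains that do not contain the origin}\label{sec:affine}

If $\Omega$ contains a scalar point, a translation reduces matters to the case already treated. Some domains, such as the domain of $(X_1X_2-X_2X_1)^{-1}$, contain none. These can be handled by adding a variable.

\begin{theorem}\label{thm:affine}
Let $\Omega$ be a uniform domain, not necessarily containing $0$, and let $f\in\cO(\Omega)$. There are operators $A_0,\dots,A_d$ and vectors $b,c$ such that the pencil
\[
\mathsf L(X)=I\otimes A_0-\sum_{j=1}^dX_j\otimes A_j
\]
is invertible exactly on $\wh\Omega$, its inverse is bounded on every $U_k$, and $f(X)=(I\otimes b)^*\mathsf L(X)^{-1}(I\otimes c)$ on $\Omega$.
\end{theorem}

\begin{proof}
Let $\Gamma$ be the circle $|\lambda-1|=1/2$. Consider tuples $\mathbf X=(X_0,X)\in\bM^{d+1}$ such that $X_0$ has no eigenvalue on $\Gamma$. Let $P$ be the Riesz projection of $X_0$ for the inside of $\Gamma$. If $P\ne0$, factor $P=VW$ with $WV=I$ and put $\mathbf X^\flat=WXV$; this is defined up to similarity. For a similarity invariant set $\cW\subset\bM^d$, let $\cW^+$ consist of those $\mathbf X$ with $P=0$ or $\mathbf X^\flat\in\cW$.

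The projection $P$ is a polynomial in $X_0$, and one polynomial serves for any finite number of tuples. Hence intertwiners restrict to intertwiners of the compressed tuples, and $\flat$ preserves kernels, cokernels and extensions. It follows that $\cW^+$ is wide whenever $\cW$ is. It also follows that $f^+(\mathbf X)=Vf(\mathbf X^\flat)W$, interpreted as zero if $P=0$, is an NC function on $\Omega^+:=(\wt\Omega)^+$.

Choose $m_k\ge2+\sup_{X\in U_k}\|X\|$ with $m_{k+1}\ge2m_k$. Let $U_k^+$ consist of those $\mathbf X$ for which $\|\mathbf X\|\le m_k$, the resolvent of $X_0$ is bounded by $m_k$ on $\Gamma$, and either $P=0$ or there is a factorization with $\|V\|,\|W\|\le m_k$ and $WXV\in U_k$. These are bounded NC sets that increase to $\Omega^+$, and $0\in U_1^+$.

Perturb $\mathbf X\in U_k^+$ by a tuple of small norm $\delta$. The new Riesz projection $P'$ satisfies $\|P'-P\|=O(\delta)$, where all constants depend only on $k$. The matrix $s=P'P+(I-P')(I-P)$ is within $O(\delta)$ of $I$, and $P'=(sV)(Ws^{-1})$. The compression given by this factorization is within $O(\delta)$ of $WXV$. For small $\delta$, the perturbed tuple therefore lies in $U_{k+1}^+$. Thus $\Omega^+$ is a uniform domain and $f^+\in\cO(\Omega^+)$.

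Apply Theorem \ref{thm:main} to $f^+$ and restrict the resulting pencil to the tuples $(I,X)$. For $X\in U_k$ we have $(I,X)\in U_k^+$ and $f^+(I,X)=f(X)$. The set $\{X:(I,X)\in\wh{\Omega^+}\}$ is wide and contains $\Omega$. It is contained in $\wh\Omega$, because $(\wh\Omega)^+$ is a wide set containing $\Omega^+$. So it equals $\wh\Omega$.
\end{proof}

\section{Envelopes and domains of holomorphy}

\begin{theorem}\label{thm:envelope}
Let $\Omega$ be a uniform domain.
\begin{enumerate}
\item The set $\wh\Omega$ has a uniform exhaustion for which $f\mapsto\wh f$ is a topological isomorphism of $\cO(\Omega)$ onto $\cO(\wh\Omega)$.
\item Every level $\wh\Omega_n$ is open and pseudoconvex. All $f$ in a residual subset of $\cO(\Omega)$ have the following property: for every $n$ and every open ball $B\subset M_n^d$ not contained in $\wh\Omega_n$, the function $\wh f$ is unbounded on every component of $B\cap\wh\Omega_n$.
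\item The continuous unital homomorphisms $\cO(\Omega)\to M_m$ are exactly the maps $f\mapsto\wh f(Y)$ with $Y\in\wh\Omega_m$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Let $U_k'$ consist of those $Y\in\wh\Omega$ for which $R(Y)=WR(X)V$ with $X\in U_k$ and $\|V\|,\|W\|\le k$. These are NC sets containing $U_k$, and they increase to $\wh\Omega$ by Lemma \ref{lem:form}. By \eqref{eq:hat}, $\|\wh f\|\le k^2\|f\|_k$ on $U_k'$. In particular, $U_k'$ is bounded.

Let $Y\in U_k'$ and $\|Z\|\le\delta_k/k^2$. Then $X+VZW\in U_{k+1}$. By the resolvent identity, the matrix $R'=WR(X+VZW)V$ satisfies
\[
R'=R(Y)+R(Y)(Z\cdot a)R'=R(Y)+R'(Z\cdot a)R(Y).
\]
Multiplying by $L(Y)$ on the left and on the right, respectively, gives $R'=R(Y+Z)$. Hence $Y+Z\in U'_{k+1}$, and (1) follows.

(2) Take $A$ as in Theorem \ref{thm:main}. The function $\max\{\|Y\|,\|L_A(Y)^{-1}\|\}$ is a continuous plurisubharmonic exhaustion of the open set $\wh\Omega_n$. For $u,v\in\cH$ define
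\[
f_{u,v}(X)=(I\otimes u)^*L_A(X)^{-1}(I\otimes v).
\]
Then $f_{u,v}\in\cO(\Omega)$, with $\|f_{u,v}\|_k\le\kappa_k\|u\|\|v\|$ for suitable constants $\kappa_k$, and its extension to $\wh\Omega$ is given by the same formula.

Let $N$ be a component as in the statement. It has a boundary point in $B\setminus\wh\Omega_n$, so $L_A^{-1}$ is unbounded on $N$. By the uniform boundedness principle, some $\wh f_{u,v}$ is unbounded on $N$. The evaluations \eqref{eq:hat} are continuous on $\cO(\Omega)$. Hence the functions whose extensions are bounded on $N$ form a proper $F_\sigma$ subspace, which is meager. There are only countably many components $N$ arising from balls with rational center and radius, and every other $N$ contains one of these. Baire's theorem completes the proof of (2).

(3) The evaluations are continuous unital homomorphisms by Theorem \ref{thm:algebraic}. Conversely, let $\pi\colon\cO(\Omega)\to M_m$ be one, and put $Y_j=\pi(z_j)$. Given $f$, choose $(A,b,c)$ as in Theorem \ref{thm:main}. The map $(u,v)\mapsto\pi(f_{u,v})$ is bounded and sesquilinear, so there is $R'\in M_m\otimes B(\cH)$ with $(I\otimes u)^*R'(I\otimes v)=\pi(f_{u,v})$. Applying $\pi$ to
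\[
f_{u,v}-\sum_jz_jf_{A_j^*u,v}=\langle v,u\rangle=f_{u,v}-\sum_jf_{u,A_jv}z_j
\]
gives $L_A(Y)R'=I=R'L_A(Y)$. Therefore $Y\in\dom(L_A^{-1})=\wh\Omega$, and $\pi(f)=\pi(f_{b,c})=\wh f(Y)$.
\end{proof}

\begin{corollary}\label{cor:homs}
Let $\Omega$ and $\Omega'$ be uniform domains and let $\Phi\colon\cO(\Omega)\to\cO(\Omega')$ be a continuous unital homomorphism. Put $g=(\Phi(z_1),\dots,\Phi(z_d))$. Then $\wh g$ maps $\wh{\Omega'}$ into $\wh\Omega$, and $\wh{\Phi(f)}=\wh f\circ\wh g$ for all $f$. In particular, every topological isomorphism is implemented by an NC biholomorphism of the envelopes.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:envelope}(3) to $f\mapsto\wh{\Phi(f)}(Y)$ for each $Y\in\wh{\Omega'}$.
\end{proof}

\begin{theorem}\label{thm:levi}
For $\Omega\subset\bM^d$ containing $0$, the following are equivalent:
\begin{enumerate}
\item $\Omega=\dom(L_A^{-1})$ for some $A\in B(\cH)^d$.
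\item $\Omega$ is a uniform domain closed under similarities, kernels and cokernels.
\item $\Omega$ is a uniform domain, and every continuous unital homomorphism from $\cO(\Omega)$ to a matrix algebra is evaluation at a point of $\Omega$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (1). Then $\Omega$ is wide by Lemma \ref{lem:wide}. A Neumann series shows that the sets
\[
U_k=\{X\in\Omega:\|X\|\le2^k,\ \|L_A(X)^{-1}\|\le2^k\}
\]
form a uniform exhaustion, with $\delta_k=2^{-k-1}(1+\sum_j\|A_j\|)^{-1}$. This gives (2).

A similarity invariant uniform domain is closed under extensions, so (2) says that $\Omega$ is a uniform domain with $\Omega=\wh\Omega$. This implies (1) by Theorem \ref{thm:main}. It is equivalent to (3) by Theorem \ref{thm:envelope}(3), since an evaluation determines its point.
\end{proof}

The next two examples show that condition (2) cannot be simplified in either of the obvious ways.

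\begin{example}\label{ex:nonuniform}
Levelwise openness cannot replace uniformity. Let $D\subset\bC^d$ be any open set containing $0$. Let $\Omega$ consist of the tuples all of whose one dimensional composition factors belong to $D$. This set is wide by the Jordan--H\"older theorem. Its complement is closed at every level, by compactness of the space of flags of subspaces. But $\Omega_1=D$ need not be pseudoconvex.
\end{example}

\begin{example}\label{ex:notfull}
The domain of a pencil need not contain the composition factors of its points. Let $s$ be the unilateral shift, and put
\[
A=(I-s,\ I-s^*,\ ss^*-I),\qquad X=(E_{11},E_{22},E_{12})\in M_2^3 .
\]
Then $L_A(X)=\ext s{I-ss^*}{s^*}$ is unitary. At the composition factors $(1,0,0)$ and $(0,1,0)$ of $X$, the pencil takes the noninvertible values $s$ and $s^*$.
\end{example}

\section{Balanced domains and spectral radii}

A set $\Omega$ is \emph{balanced} if $\lambda\Omega\subset\Omega$ whenever $|\lambda|\le1$. For such sets the phenomenon in Example \ref{ex:notfull} does not occur.

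\begin{theorem}\label{thm:balanced}
Let $\Omega$ be a balanced uniform domain and let $A$ be any operator tuple with $\dom(L_A^{-1})=\wh\Omega$. For $X\in\bM^d$, the following are equivalent:
\begin{enumerate}
\item $X\in\wh\Omega$.
\item $\rho(X\cdot A)<1$.
\item Every composition factor of $X$ is similar to a composition factor of a point of $\Omega$.
\end{enumerate}
\end{theorem}

\begin{proof}
The set $\{X:\lambda X\in\wh\Omega\text{ for all }|\lambda|\le1\}$ is wide and contains $\Omega$, so $\wh\Omega$ is balanced. Thus $X\in\wh\Omega$ exactly when $I-\lambda X\cdot A$ is invertible for all $|\lambda|\le1$. This proves that (1) and (2) are equivalent.

The spectral radius of a block triangular operator is the largest spectral radius of its diagonal blocks. Hence $\rho(X\cdot A)$ is the maximum of the same quantity over the composition factors of $X$, and (3) implies (2). Finally, the tuples satisfying (3) form a wide set containing $\Omega$, so (1) implies (3).
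\end{proof}

\begin{corollary}\label{cor:radius}
A function $\phi\colon\bM^d\to[0,\infty)$ has the form $\phi(X)=\rho(\sum_jX_j\otimes A_j)$ for some tuple $A$ of Hilbert space operators if and only if
\begin{enumerate}
\item $\phi(\lambda X)=|\lambda|\phi(X)$ for $\lambda\in\bC$;
\item $\phi$ is invariant under similarities, and $\phi\ext YZX=\max\{\phi(Y),\phi(X)\}$;
\item $\{\phi<1\}$ is a uniform domain.
\end{enumerate}
In particular, these conditions imply that $\log\phi$ is plurisubharmonic on every level.
\end{corollary}

\begin{proof}
Under these conditions, $\{\phi<1\}$ is a wide balanced uniform domain. By Theorems \ref{thm:main} and \ref{thm:balanced}, it equals $\{X:\rho(X\cdot A)<1\}$ for some $A$. Homogeneity gives $\phi(X)=\rho(X\cdot A)$.

Conversely, such a function satisfies (1) and (2). The sets of $X$ with $\|X\|\le2^k$ and $\|L_A(\lambda X)^{-1}\|\le2^k$ for all $|\lambda|\le1$ form a uniform exhaustion of $\{\phi<1\}$. The last assertion follows from Vesentini's theorem \cite{Ves}.
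\end{proof}

\begin{example}[Operator space balls]
Let $\cE$ be an operator space structure on $\bC^d$. By \cite[Theorem 2.7]{SS}, the similarity envelope of $\bB_\cE$ is $\{\rho_\cE<1\}$. This set is wide, so it equals $\wh{\bB_\cE}$. Theorems \ref{thm:main} and \ref{thm:balanced} give every $f\in\cO(\bB_\cE)$ a realization with
\[
\rho(X\cdot A)=\rho_\cE(X),\qquad X\in\bM^d .
\]
Since $L_A^{-1}$ is bounded on each $r\bB_\cE$ with $r<1$, the Cauchy estimates show that its Neumann series converges uniformly on these balls. By \cite[Theorem 6.1]{SSS}, $\rho_{\cE^*}(A)<r^{-1}$ if and only if $L_A$ is invertible in $A(r'\bB_\cE)\otimes B(\cH)$ for some $r'>r$; here $A(r'\bB_\cE)$ is the uniform closure of the polynomials. It follows that $\cO(\bB_\cE)$ consists precisely of the functions having a realization with $\rho_{\cE^*}(A)\le1$. This is a converse to \cite[Corollary 6.2]{SSS}.
\end{example}

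\section{The scalar level}

For a nonempty compact set $K\subset\bC^d$, a \emph{$K$-diagonal tuple} is a direct sum of points of $K$. Let $\Omega(K,\delta)$ be the set of tuples at distance less than $\delta$ from a $K$-diagonal tuple. It is a uniform domain, where $U_k$ is defined by the distance being at most $(1-2^{-k})\delta$. Wide closures commute with translation by scalar points, so we may assume that $0\in K$.

\begin{theorem}\label{thm:scalar}
For every $\delta>0$, the set $\wh{\Omega(K,\delta)}_1$ is a pseudoconvex neighborhood of $K$. Conversely, let $D\subset\bC^d$ be a pseudoconvex open set containing $K$, and let $f$ be holomorphic on $D$. Then for some $\delta>0$ we have $\wh{\Omega(K,\delta)}_1\subset D$, and on this set $f$ agrees with the extension of a bounded NC function on $\Omega(K,\delta)$.
\end{theorem}

\begin{proof}
The first assertion follows from Theorem \ref{thm:envelope}. For the converse we use the classical facts that $D$ is Stein, that it admits a proper holomorphic map into some $\bC^r$, and Cartan's Theorem B; see \cite[Chapters 4, 5 and 7]{Hor}. Choose a proper holomorphic map $g\colon D\to\bC^r$ with $g_1=f$. Its graph $M$ is a closed submanifold of $\bC^{d+r}$. We denote the coordinates by $\zeta=(x,y)$.

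By Theorem B, there is an entire map $F^0\colon\bC^{d+r}\to\bC^r$ that agrees with $y-g(x)$ modulo the square of the ideal sheaf of $M$. Thus $F^0=0$ and $\partial_yF^0=I$ on $M$. In particular, $M$ is open and closed in the zero set of $F^0$. There is therefore an entire function $u$ equal to $0$ on $M$ and to $1$ on the rest of this zero set.

Consider free power series $\sum c_w\zeta^w$ such that $\sum|c_w|t^{|w|}<\infty$ for all $t>0$. Such a series defines an NC function on $\bM^{d+r}$. On bounded sets, this function and its difference operator are Lipschitz, uniformly in the matrix sizes. We regard entire functions as series of this kind by writing the variables of each monomial in a fixed order. For an $r$-tuple $F$ of such series, put
\[
\Delta_yF(P,Q)(H)=\Delta F(P,Q)(0,H).
\]
For scalar points $p,q$ this is an $r\times r$ matrix, which is entire in $(p,q)$ and equals $\partial_yF(p)$ when $p=q$.

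The function $\Delta_yF^0-I$ vanishes on the diagonal of $M\times M\cong D\times D$. By Theorem B, for $p=(x,y)$ and $q=(x',y')$ in $M$ we can write
\[
\Delta_yF^0(p,q)-I=\sum_{i=1}^d(x_i-x_i')h_i(p,q),
\]
where the matrix functions $h_i$ are holomorphic on $M\times M$ and extend to entire functions. Expand the $(k,l)$ entry of $h_i$ as $\sum c^{ikl}_{\mu\nu}p^\mu q^\nu$, and define
\[
F_k=F_k^0-\sum_{i,l}\sum_{\mu,\nu}c^{ikl}_{\mu\nu}\,\zeta^\mu(x_iy_l-y_lx_i)\zeta^\nu .
\]
The commutator vanishes at scalar points, and its difference operator at $(p,q)$ maps $(0,H)$ to $(x_i-x_i')H_l$. Hence $F=F^0$ at scalar points, and $\Delta_yF(p,q)=I$ for $p,q\in M$. It follows, entry by entry, that
\[
F(P)=0,\qquad u(P)=0,\qquad\Delta_yF(P,Q)=\id
\]
whenever $P$ and $Q$ have the form $(N,g(N))$ with $N$ a $K$-diagonal tuple.

Choose $\eta>0$ so that $\|\Delta_yF(P,Q)-\id\|\le1/2$ and $\|u(P)\|\le1/2$ whenever $P$ and $Q$ are within $\eta$ of tuples of this form. Then choose $0<\delta\le\eta$ so that $\|F(X,g(N))\|\le\eta/2$ whenever $N$ is $K$-diagonal and $\|X-N\|<\delta$. For such $X$ and $N$, formula \eqref{eq:diff} shows that $G\mapsto G-F(X,G)$ has Lipschitz constant at most $1/2$ on the closed ball of radius $\eta$ about $g(N)$, and maps this ball into itself. So there is a $G$ in the ball with $F(X,G)=0$.

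Let $(X,G)$ and $(X',G')$ be two solutions obtained in this way, and let $T\colon X\to X'$ be an intertwiner. By \eqref{eq:diff},
\[
0=F(X',G')T-TF(X,G)=\Delta_yF\big((X',G'),(X,G)\big)(G'T-TG),
\]
and therefore $G'T=TG$. Taking $T=I$ shows that $G$ depends only on $X$. Thus $G$ is a tuple of bounded NC functions on $\Omega=\Omega(K,\delta)$.

By uniqueness in Theorem \ref{thm:algebraic}, $F(z,\wh G)=0$ on $\wh\Omega$, and $u(z,\wh G)$ is the extension of $u(z,G)$. Let $x\in\wh\Omega_1$. Applying \eqref{eq:hat} to the powers of $u(z,G)$ gives $|u(x,\wh G(x))|\le1/2$. Since also $F^0(x,\wh G(x))=0$, we conclude that $(x,\wh G(x))\in M$. That is, $x\in D$ and $\wh G_1(x)=f(x)$.
\end{proof}

\begin{example}
Let $d\ge2$ and let $K$ be a Euclidean sphere. Every pseudoconvex neighborhood of $K$ contains the ball bounded by $K$. Consequently, for every $\delta>0$, each point of the ball is a composition factor of a tuple within $\delta$ of a $K$-diagonal tuple. In this way the Hartogs phenomenon for scalars is accounted for by linear algebra at higher levels.
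\end{example}

By Theorems \ref{thm:main} and \ref{thm:scalar}, a holomorphic function on a pseudoconvex set $D$ has an operator realization whose scalar domain lies in $D$ and contains any prescribed compact subset of $D$. Our argument does not produce one pencil for all compact subsets at once.

\begin{quest}
Is every pseudoconvex open subset of $\bC^d$ containing $0$ the first level of $\dom(L_A^{-1})$ for some operator tuple $A$?
\end{quest}

\end{document}
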